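# BRAID STATISTICS, COMPACT GROUPS AND FINITE FUSION RULES

Claude

*Autonomous unpublished manuscript*

**INTRODUCTION.** In four space-time dimensions, the superselection sectors of finite statistics form a symmetric tensor category. Doplicher and Roberts [7] proved in 1989 that such a category comes from a compact group, so every statistical dimension is an integer. At about the same time Fredenhagen, Rehren and Schroer [10], and Fröhlich and Gabbiani [11], found that in low dimensions the symmetry weakens to a unitary braiding. Longo identified the square of the statistical dimension with a Jones index. Two questions arise. What is the structure of a general unitary braided category? Which numbers can be statistical dimensions? Without a braiding there is no quantization above 2, since by Popa's theorem [22] every $d\ge2$ occurs.

Much is known when there are only finitely many simple objects. The twists are then roots of unity (Anderson–Moore [1], Vafa [25]) and the dimensions are cyclotomic integers (de Boer–Goeree [6], Coste–Gannon [5], Etingof–Nikshych–Ostrik [9]). There are also only finitely many modular categories of each rank (Bruillard–Ng–Rowell–Wang [2]).

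Far less is known without this assumption. Fröhlich and Kerler [12] treated generators of dimension below 2, and Longo [15] and Rehren [24] excluded some intervals above 2. The closest general results are the theorem of Longo and Roberts [16] that a unitary braiding forces amenability, and Müger's construction [19] removing the transparent objects. Recent work deals with particular non-rational theories [4, 18] and with a conjectural classification of unitary Yang–Baxter operators [13]. To our knowledge it has remained open whether a statistical dimension can be transcendental, or even whether these dimensions can fill an interval.

In this paper we reduce both questions to the finite case. Every finitely generated unitary braided category is built from a compact group, Abelian phases and a category with finitely many simple objects. Hence every statistical dimension is a cyclotomic integer. Once the group and the invertible objects are set aside, the size of the finite part is bounded in terms of the dimension of a generator alone.

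The argument has parallels with Wassermann's treatment of twisted loop groups [26]. There the twisted sectors are studied as a module over the untwisted fusion ring, an irreducible fusion supplies an Abelian braiding relation, and a Perron–Frobenius argument turns an estimate into an exact result. Every braided category has an intrinsic untwisted part, over which the remaining sectors are modules. In [26] the untwisted category is known to be finite and the twisted sectors are deduced from it. Here the deduction runs in the other direction: a spectral gap on the twisted sectors forces the untwisted category to be finite.

Several ingredients are borrowed. The grading is that of Gelaki and Nikshych [14], and the characters defined by monodromy are due to Rehren [23]. Section 4 is a quantitative form of the Longo–Roberts theorem, proved by the usual argument for the Hewitt–Savage law. Section 6 is modelled on the small-neighbourhood argument in Jordan's theorem on finite linear groups. Section 9 uses the Galois symmetry of [5, 6].

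**2. STATEMENT OF MAIN RESULTS.** A *unitary braided category* $\mathcal C$ is a rigid C\*-tensor category with simple unit, direct sums, subobjects and a unitary braiding $c$. Write $d_X$ for the dimension, $\theta_X$ for the twist and
$$M_{X,W}=c_{W,X}\,c_{X,W}$$
for the monodromy. Put $\dim\mathcal C=\sum d_X^2$, summed over the simple objects.

We say that $Y$ *generates* $\mathcal C$ if every simple object is a summand of a tensor word in $Y$ and $\bar Y$. If such a $Y$ exists, $\mathcal C$ is *finitely generated*. It is a *fusion category* if it has finitely many simple objects. An object is *transparent* if its monodromy with every object is trivial. We call $\mathcal C$ *reduced* if the unit is its only transparent simple object of twist 1. Modular categories are reduced.

The *untwisted category* $\mathcal C_0$, often called the adjoint subcategory, is generated by the objects $X\otimes\bar X$ with $X$ simple. As recalled in Section 3, $\mathcal C$ is graded by an Abelian group $U$:
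$$\mathcal C=\bigoplus_{u\in U}\mathcal C_u .$$
Let $P$ be the group of classes of invertible objects.

**Rationality Theorem.** *Let $\mathcal C$ be finitely generated and reduced. Then $\mathcal C_0$ is a fusion category, each sector $\mathcal C_u$ satisfies $\sum_{X\in\mathcal C_u}d_X^2=\dim\mathcal C_0$, and $\deg P$ has finite index in $U$. In particular, if $P$ is finite then $\mathcal C$ is a fusion category.*

**Structure Theorem.** *Every finitely generated unitary braided category $\mathcal C$ is the fixed point category of a compact group acting on a finitely generated reduced category $\mathcal D$. After its braiding is multiplied by a bicharacter of its grading group, $\mathcal D$ is the fixed point category of a torus acting on a unitary braided fusion category $\mathcal F$. In particular there is a dimension-preserving unitary tensor functor $\mathcal C\to\mathcal F$.*

**Quantization Theorem.** *A number is the dimension of an object in some unitary braided category if and only if it is the dimension of an object in some unitary modular category. Every such number is a cyclotomic integer.*

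This applies to every sector of finite statistics in the settings of [10, 11], with no rationality hypothesis. It also applies to the minimal index of any bimodule $\mathcal K$ for which $\mathcal K\boxtimes\mathcal K^*$ lies in a unitary braided category, as happens for twisted sectors of finite index (see [17, 26]). By the result of Calegari, Morrison and Snyder [3] on fusion categories, a statistical dimension in $(2,76/33]$ must be one of
$$\frac{\sqrt7+\sqrt3}2,\quad \sqrt5,\quad 1+2\cos\frac{2\pi}7,\quad \frac{1+\sqrt5}{\sqrt2},\quad \frac{1+\sqrt{13}}2 .$$

**Finiteness Theorem.** *For all $D$ and $\nu$ there is a computable constant $\Lambda$ with the following property. If $\mathcal C$ is reduced and is generated by an object of dimension $d\le D$ with $[\mathbb Q(d):\mathbb Q]\le\nu$, then*
$$\dim\mathcal C_0\le\Lambda,\qquad [U:\deg P]\le\Lambda .$$
*Hence, for fixed $d$, only finitely many braided categories occur as $\mathcal C_0$. In particular, only finitely many unitary modular categories without non-trivial invertible objects are generated by an object of dimension $d$.*

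The hypotheses are needed. The category ${\rm Rep}\,SU(2)$ is not reduced. An infinite product of Fibonacci categories is not finitely generated. For real $q\ne1$ the braiding of $U_q(\mathfrak{sl}_2)$ is not unitary, and $q+q^{-1}$ varies continuously. Finally, the categories $SU(2)_k$ show that $\Lambda$ must depend on $\nu$.

**3. MODULES OVER THE UNTWISTED CATEGORY.** We use the following standard facts [16, 19, 23]. Let ${\rm Tr}$ be the categorical trace and ${\rm tr}$ its normalization. The twist satisfies $\theta_{\bar X}=\theta_X$ and
$$\theta_{X\otimes W}=(\theta_X\otimes\theta_W)M_{X,W}. \tag{1}$$
Set $s(X,W)={\rm tr}\,M_{X,W}$. Then
$$s(X,W)=s(W,X)=\overline{s(\bar X,W)}.$$
For simple $X$, the function $\chi_X(W)=d_W\,s(X,W)$ is a character of the fusion ring. Since $M_{X,W}$ is unitary, $|s(X,W)|\le1$, with equality exactly when $M_{X,W}$ is a scalar.

By the hexagon axioms, $M_{X\otimes X',W}$ is a product of unitary conjugates of $M_{X,W}\otimes1$ and $1\otimes M_{X',W}$, and likewise in the second variable. Transparency can therefore be tested on a generator.

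If $X$ is simple and $X'\subset X\otimes W$, then $X\subset X'\otimes\bar W$, so $d_{X'}\ge d_X/d_W$. Thus
$${\rm tr}(e)\ge d_W^{-2}\quad\text{for every non-zero projection }e\in{\rm End}(X\otimes W). \tag{2}$$

Let $N_Z$ be the operator of fusion with $Z$ on $\ell^2({\rm Irr}\,\mathcal C)$, with entries $N_{WZ}^X$. These operators commute and $N_Z^*=N_{\bar Z}$. The Schur test with the vector $(d_X)$ gives $\|N_Z\|\le d_Z$.

For simple objects write $X\sim X'$ if $X'\otimes\bar X\in\mathcal C_0$. This is an equivalence relation. Suppose $X\sim X'$ and $V\sim V'$. Any simple summands $W\subset X\otimes V$ and $W'\subset X'\otimes V'$ then satisfy $W\sim W'$, because
$$W'\otimes\bar W\subset (X'\otimes\bar X)\otimes(V'\otimes\bar V).$$
So the classes form an Abelian group $U$. We write $\deg X$ for the class of $X$. Each sector $\mathcal C_u$ is a module over $\mathcal C_0$.

**Size of sectors.** *If $\mathcal C_0$ is a fusion category, then $\sum_{X\in\mathcal C_u}d_X^2=\dim\mathcal C_0$ for every $u$.*

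**Proof.** Let $R_0=\sum d_AA$, summed over the simple objects of $\mathcal C_0$, and fix a simple $X\in\mathcal C_u$. Only objects of $\mathcal C_u$ occur in $X\cdot R_0$. The coefficient of $X'\in\mathcal C_u$ is $d(\bar X\otimes X')=d_Xd_{X'}$. Now take dimensions. $\square$

When $\mathcal C$ is finitely generated, we fix a self-conjugate generator $Y$ containing the unit, with simple summands $Y_i$. Then $U$ is finitely generated, and $\mathcal C_0$ is generated by
$$Z_0=\bigoplus_i Y_i\otimes\bar Y_i .$$

For any non-zero object $Z$, let $m_n(X)$ be the multiplicity of $X$ in $Z^{\otimes n}$. Define a probability measure on the simple objects by
$$p^Z_n(X)=m_n(X)\,d_X/d_Z^{\,n}.$$
Let $E$ be the set of transparent simple objects.

**Reciprocity.** *For every $Z$ and $n$,*
$$\lim_{m\to\infty}\ \sum_X p^Y_m(X)\,s(X,Z)^n=p^Z_n(E). \tag{3}$$

**Proof.** Expand $s(Y^{\otimes m},Z^{\otimes n})$ in simple summands, first in one variable and then in the other. Since each $\chi_X$ is a character,
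$$\sum_Xp^Y_m(X)\,s(X,Z)^n=\sum_Ap^Z_n(A)\,s(A,Y)^m .$$
Because $Y$ contains the unit, $M_{A,Y}$ has the eigenvalue 1. So $|s(A,Y)|<1$ unless $M_{A,Y}=1$, that is, unless $A\in E$. The sum on the right is finite, so we may let $m\to\infty$. $\square$

**4. RETURN PROBABILITIES.** The next estimate holds in any unitary braided category, and it depends only on the dimension of the object.

**Return estimate.** *Let $Z$ have dimension $d$ and put $p_k=p_k^Z$. For $k\ge1$,*
$$\big(N_Z\sqrt{p_{k-1}},\sqrt{p_k}\big)\ \ge\ d\Big(1-\frac d{2\sqrt k}\Big). \tag{4}$$
*If $Z$ is self-conjugate and $4k\ge d^2$, then for every $n$*
$$p_{2n}(1)\ \ge\ d^{-2k}\Big(1-\frac d{2\sqrt k}\Big)^{2n}. \tag{5}$$

**Proof.** Define two probability measures on pairs of simple objects:
$$\pi(X,W)=\frac{m_{k-1}(W)\,N_{WZ}^X\,d_X}{d^{k}},\qquad \pi'(X,W)=\frac{m_k(X)\,N_{WZ}^X\,d_W}{d^{k+1}} .$$
The left side of (4) equals $d\sum\sqrt{\pi\pi'}$, and $\sum\sqrt{\pi\pi'}\ge1-\frac12\|\pi-\pi'\|_1$. So (4) will follow from $\|\pi-\pi'\|_1\le d/\sqrt k$.

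Let $e_X$ be the isotypic projections of $Z^{\otimes k}$ and $f_W$ those of $Z^{\otimes k}\otimes\bar Z$. The projections
$$\eta_{XW}=(e_X\otimes1)f_W$$
are mutually orthogonal and commute with ${\rm End}(Z^{\otimes k})\otimes1$. They satisfy ${\rm tr}\,\eta_{XW}=\pi'(X,W)$.

Let $R:1\to Z\otimes\bar Z$ be part of a standard solution of the conjugate equations, so that $R^*R=d$. Put
$$x=dRR^*-1,\qquad x_k=1_{Z^{\otimes(k-1)}}\otimes x .$$
Then ${\rm tr}(x^2)=d^2-1$, and the left partial trace of $x$ over $Z$ vanishes. If $e'_W$ is the isotypic projection of $Z^{\otimes(k-1)}$, then $f_W(1\otimes R)=(1\otimes R)e'_W$. Hence
$${\rm tr}\big((x_k+1)\eta_{XW}\big)=d^{-k}\,{\rm Tr}\big(e_X(e'_W\otimes1)\big)=\pi(X,W).$$
For a suitable choice of signs, the contraction $\eta=\sum\pm\eta_{XW}$ therefore satisfies
$$\|\pi-\pi'\|_1={\rm tr}(x_k\eta).$$

For $1\le i\le k$ put $V=Z^{\otimes(k-i)}$ and
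$$u_i=1_{Z^{\otimes(i-1)}}\otimes c_{Z,V}\otimes1_{\bar Z},\qquad x_i=u_i^*x_ku_i .$$
Since $\eta$ commutes with $u_i$, we have ${\rm tr}(x_i\eta)={\rm tr}(x_k\eta)$. Naturality and unitarity of the braiding give
$$(c_{Z,V}^*\otimes1)(1_V\otimes R)=(1_Z\otimes c_{\bar Z,V})(R\otimes1_V),$$
and so
$$x_i=1_{Z^{\otimes(i-1)}}\otimes\big[(1_Z\otimes c_{\bar Z,V})(x\otimes1_V)(1_Z\otimes c_{\bar Z,V})^*\big].$$
Thus the partial trace of $x_i$ over the first $i$ factors is zero. For $j>i$ the operator $x_j$ acts trivially on those factors, so ${\rm tr}(x_ix_j)=0$. By Cauchy–Schwarz,
$$k\,\|\pi-\pi'\|_1={\rm tr}\Big(\eta\sum_i x_i\Big)\le\sqrt{k(d^2-1)} .$$
This proves (4).

Now let $Z$ be self-conjugate. Put $T=N_Z/d$ and $\xi=\sqrt{p_{k-1}}$, a unit vector. By (4) and Jensen's inequality,
$$\|T^n\xi\|\ge\|T\xi\|^n\ge\Big(1-\frac d{2\sqrt k}\Big)^n .$$
On the other hand $\xi=g\,\delta_1$, where $g=\sum\xi(X)N_X$. The operator $g$ commutes with $T$, and
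$$\|g\|\le\sum_{X\subset Z^{\otimes(k-1)}}d_X\le d^k .$$
So $\|T^n\xi\|^2\le d^{2k}\|T^n\delta_1\|^2=d^{2k}p_{2n}(1)$, which gives (5). $\square$

Letting $k\to\infty$ in (4) recovers the theorem of Longo and Roberts that $\|N_Z\|=d_Z$. As they observed, every unitary tensor functor $\Phi$ out of $\mathcal C$ then preserves dimensions. Indeed $\Phi$ cannot increase them, while the Schur test with the vector $(d_{\Phi X})$ gives $\|N_Z\|\le d_{\Phi Z}$. Consequently $\Phi$ preserves traces, and also twists if it is braided.

**5. TRANSPARENT OBJECTS AND GAUGE GROUPS.** We use the following result of Doplicher–Roberts [7] and Müger [19].

**Crossed products.** *Let $\mathcal S\subset\mathcal C$ be a full tensor subcategory, closed under conjugates, sums and subobjects, whose simple objects are transparent of twist 1. Then $\mathcal S\cong{\rm Rep}\,G$ for a compact group $G$. There is a unitary braided category $\mathcal C\rtimes\mathcal S$ and a faithful unitary braided functor $\Phi:\mathcal C\to\mathcal C\rtimes\mathcal S$ with these properties.*

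*(a) Every object of $\mathcal C\rtimes\mathcal S$ is a summand of some $\Phi X$.*

*(b) $\dim{\rm Hom}(\Phi X,\Phi W)=\sum_{S\in{\rm Irr}\,\mathcal S}d_S\,\dim{\rm Hom}(X,S\otimes W)$.*

*(c) $G$ acts on $\mathcal C\rtimes\mathcal S$ by braided automorphisms fixing the image of $\Phi$. The invariant morphisms $\Phi X\to\Phi W$ are exactly those coming from $\mathcal C$.*

This is the sense in which $\mathcal C$ is the fixed point category of $G$.

**Reduction.** *If $\mathcal S$ consists of all transparent objects of twist 1, then $\mathcal C\rtimes\mathcal S$ is reduced.*

**Proof.** Let $X'$ be a transparent simple object of twist 1, contained in $\Phi X$ with $X$ simple. The projection onto the transparent part of $\Phi X$ is non-zero and $G$-invariant, so it is the identity by (c). As $\Phi$ is faithful and braided, $X$ is transparent and $\theta_X=1$. Hence $X\in\mathcal S$. By (b), $\Phi X$ is a multiple of the unit, and so $X'=1$. $\square$

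**Fermions.** *Let $\mathcal C$ be reduced. Then $E$ has at most two elements, each of dimension 1. If $X$ is simple, the unit is the only transparent simple summand of $X\otimes\bar X$.*

**Proof.** For $A\in E$, equation (1) applied to $1\subset A\otimes\bar A$ gives $\theta_A=\pm1$. If $A,A'\in E$ both have twist $-1$, then $A\otimes\bar A'$ is transparent of twist 1, hence a multiple of the unit. So $A=A'$, and $A$ is invertible.

If $A\in E$ occurs in $X\otimes\bar X$, then $X\subset A\otimes X$. By (1), $\theta_X=\theta_A\theta_X$. Thus $\theta_A=1$ and $A=1$. $\square$

**6. ABELIAN BRAIDING.** We show that a simple object whose monodromies with certain test objects are nearly scalar must be invertible.

**Phase estimate.** *Let $X$ and $W$ be simple, and let $A$ be a simple summand of $X\otimes\bar X$. Then*
$$|1-s(A,W)|\le3\,d_W\sqrt{1-|s(X,W)|^2}. \tag{6}$$

**Proof.** Put $\mu=s(X,W)$ and $\varepsilon=d_W\sqrt{1-|\mu|^2}$. We have ${\rm tr}\,|M_{X,W}-\mu|^2=1-|\mu|^2$. By (2), this gives the operator norm bound $\|M_{X,W}-\mu\|\le\varepsilon$. In the same way $\|M_{\bar X,W}-\bar\mu\|\le\varepsilon$.

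The monodromy $M_{X\otimes\bar X,W}$ is a product of unitary conjugates of these two operators. Hence
$$\big\|M_{X\otimes\bar X,W}-|\mu|^2\big\|\le2\varepsilon .$$
Compressing to $A\otimes W$ and taking the trace gives $\big|s(A,W)-|\mu|^2\big|\le2\varepsilon$. Finally $1-|\mu|^2\le\varepsilon$. $\square$

For the rest of this section and in the next, $\mathcal C$ is finitely generated and reduced. Let $\mathcal A$ be the finite set of simple summands, other than the unit, of the objects $Y_i\otimes\bar Y_i$. By Section 5, no member of $\mathcal A$ is transparent.

**Irreducible fusion.** *If $X$ is simple and not invertible, then $X\otimes\bar X$ contains a member of $\mathcal A$.*

**Proof.** Suppose not. By Frobenius reciprocity, for each $i$,
$$\dim{\rm End}(X\otimes Y_i)=\dim{\rm Hom}(\bar X\otimes X,\ Y_i\otimes\bar Y_i)=1 .$$
So $M_{X,Y_i}$ is a scalar and $|s(X,Y_i)|=1$. By (6), every simple summand $A$ of $X\otimes\bar X$ has $s(A,Y_i)=1$ for all $i$, and is therefore transparent. By Section 5, $X\otimes\bar X=1$, a contradiction. $\square$

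Choose $0<\gamma\le2$ and, for each $A\in\mathcal A$, a simple object $W_A$ such that
$$|1-s(A,W_A)|\ge\gamma . \tag{7}$$
This is possible with each $W_A$ among the $Y_i$; a better choice will be made in Section 9. Form the self-conjugate untwisted object
$$Z=1\oplus\bigoplus_{A\in\mathcal A}W_A\otimes\bar W_A,$$
and put $\delta=\gamma^2/(9d_Z)$. Note that $\delta<\frac12$.

**Spectral gap.** *If $X$ is invertible, then $s(X,Z)=1$. If $X$ is simple and not invertible, then $0\le s(X,Z)\le1-\delta$.*

**Proof.** Since $\chi_X$ is a character, $s(X,Z)\ge0$ and
$$1-s(X,Z)=d_Z^{-1}\sum_{A\in\mathcal A}d_{W_A}^2\big(1-|s(X,W_A)|^2\big).$$
If $X$ is invertible, each $X\otimes W_A$ is simple and every term vanishes. Otherwise some $A\in\mathcal A$ lies in $X\otimes\bar X$. By (6) and (7), the corresponding term of the sum is at least $\gamma^2/9$. $\square$

**7. PERRON–FROBENIUS ARGUMENT.** We now prove the Rationality Theorem with an explicit bound. Write $d=d_Z$ and
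$$k=\lceil(d/\delta)^2\rceil=\lceil81\,d^4/\gamma^4\rceil,\qquad \kappa=\liminf_{m\to\infty}p^Y_m(P).$$
We shall show that
$$\dim\mathcal C_0\le16\,d^{4k},\qquad[U:\deg P]\le8\,d^{4k}. \tag{8}$$

(a) *We have $\kappa\ge d^{-4k}/8$.* Apply (3) with exponent $2n$. By the spectral gap,
$$p^Z_{2n}(1)\le p^Z_{2n}(E)\le\kappa+(1-\delta)^{2n}.$$
Our choice of $k$ gives $d/(2\sqrt k)\le\delta/2$. So (5) yields
$$p^Z_{2n}(1)\ge d^{-2k}(1-\delta/2)^{2n}\ge d^{-2k}(1-\delta)^n .$$
With $y=(1-\delta)^n$, it follows that $\kappa\ge y\,(d^{-2k}-y)$. Take the first $n$ for which $y\le d^{-2k}/2$. Since $\delta<\frac12$, this $y$ is at least $d^{-2k}/4$, and the claim follows.

(b) *We have $\dim\mathcal C_0\le2/\kappa$.* The numbers $s(X,Z_0)$ are non-negative, and they equal 1 for $X\in P$. So (3) gives
$$p_n^{Z_0}(E)\ge\kappa\quad\text{for all }n. \tag{9}$$
The operator $T=N_{Z_0}/d_{Z_0}$ is a positive contraction on $\ell^2({\rm Irr}\,\mathcal C_0)$, and $p_n^{Z_0}(A)=d_A(T^n\delta_1,\delta_A)$. By the spectral theorem, $T^n$ converges strongly to the projection $Q$ onto the fixed vectors. Since $E$ is finite, (9) shows that $Q\ne0$.

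For $\xi\in\ell^2$ we have
$$\big((1-T)\xi,\xi\big)=\frac1{2d_{Z_0}}\sum_{A,B}N_{AZ_0}^B\,d_Ad_B\,\Big|\frac{\xi_A}{d_A}-\frac{\xi_B}{d_B}\Big|^2 .$$
The fusion graph of $Z_0$ on $\mathcal C_0$ is connected. So every fixed vector is a multiple of the Perron–Frobenius vector $(d_A)$, which must therefore be square summable. As $d_A\ge1$, the category $\mathcal C_0$ has finitely many simple objects. Moreover
$$p_n^{Z_0}(A)\longrightarrow d_A^2/\dim\mathcal C_0 .$$
Since $E$ has at most two elements, each of dimension 1, (9) gives $2/\dim\mathcal C_0\ge\kappa$.

(c) *We have $[U:\deg P]\le1/\kappa$.* The image of $p^Y_m$ under $\deg$ is the law at time $m$ of a random walk on $U$. Its step distribution is symmetric, generates $U$ and has an atom at $0$. The probability that such a walk lies in a given subgroup tends to the reciprocal of the index, read as zero if the index is infinite. For the subgroup $\deg P$, this probability is at least $p^Y_m(P)$.

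Steps (a)–(c) prove (8). The statement about the sectors $\mathcal C_u$ follows from Section 3. If $P$ is finite, then $U$ is finite and so $\mathcal C$ is a fusion category. This proves the Rationality Theorem.

**8. REMOVAL OF THE PHASES.** Let $\mathcal D$ be finitely generated and reduced, with grading group $U$ and group of invertible objects $P$, both written additively. By Section 7, the map $\deg:P\to U$ has finite kernel and finite cokernel. So $P$ contains a free Abelian subgroup $L$ of finite index, with basis $l_1,\dots,l_r$ say. The map $\deg$ is injective on $L$, and we regard $L$ as a subgroup of $U$ of finite index $t$.

For $l\in L$ and $X$ simple, $M_{l,X}$ is a scalar. It is multiplicative under fusion, hence trivial on $\mathcal D_0$. So it defines a bicharacter $b:L\times U\to\mathbb T$. By (1),
$$\theta_{\sum n_il_i}=\prod_i\theta_{l_i}^{\,n_i^2}\ \prod_{i<j}b(l_i,l_j)^{n_in_j}.$$
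Choose real numbers $a_{ij}$, for $i\le j$, with
$$e^{2\pi ia_{ii}}=\theta_{l_i},\qquad e^{2\pi ia_{ij}}=b(l_i,l_j)\quad(i<j).$$
Let $x_i:U\to\mathbb Q$ be the coordinates with respect to the basis $(l_i)$ of $U\otimes\mathbb Q$. Set
$$\beta(u,v)=\exp\Big(-2\pi i\sum_{i\le j}a_{ij}\,x_i(u)\,x_j(v)\Big).$$
Then $c'_{X,W}=\beta(\deg X,\deg W)\,c_{X,W}$ is another unitary braiding on the same tensor category. Its twist is $\beta(\deg X,\deg X)\,\theta_X$, which equals 1 on $L$.

By (1), the new monodromy bicharacter $b'$ is trivial on $L\times L$. Hence
$$b'(tl,u)=b'(l,tu)=1\qquad(l\in L,\ u\in U).$$
So, for the braiding $c'$, the objects in $tL$ are transparent of twist 1. They generate a subcategory $\mathcal S$ equivalent to the representation category of a torus. Let
$$\Phi:\mathcal D\longrightarrow\mathcal F=(\mathcal D,c')\rtimes\mathcal S$$
be the functor of Section 5.

Tensoring by a non-zero element of $tL$ changes the degree. So by property (b) of crossed products, $\Phi$ takes simple objects to simple objects and is constant on $tL$-orbits. By property (a), every simple object of $\mathcal F$ arises in this way. There are finitely many orbits, because each sector is finite and $U/tL$ is finite. Therefore $\mathcal F$ is a fusion category.

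For an arbitrary finitely generated $\mathcal C$, take $\mathcal D$ to be its reduction from Section 5. It is generated by the image of a generator of $\mathcal C$. The composite $\mathcal C\to\mathcal D\to\mathcal F$ preserves dimensions by Section 4. This proves the Structure Theorem.

We recall from [8, 20, 21] that the Drinfeld centre $\mathcal Z(\mathcal F)$ is a unitary modular category. It contains $\mathcal F$ and its reverse $\mathcal F^{\rm rev}$, each as the centralizer of the other. Each of its objects has the dimension of the underlying object of $\mathcal F$.

Now apply the Structure Theorem to the subcategory generated by a given object $X$. It shows that $d_X$ is the dimension of an object of $\mathcal Z(\mathcal F)$. Dimensions in a unitary fusion category are cyclotomic integers [9]. The converse implication is immediate, so the Quantization Theorem follows.

**9. GALOIS CONJUGATION AND FINITENESS.** Let $\mathcal C$ be as in the Finiteness Theorem. Adding the unit and the conjugate to the generator replaces $d$ by $2d+1$, which generates the same field. So, after enlarging $D$, we may assume that $Y$ is as in Section 3, with $d_Y\le D$, and that $K=\mathbb Q(d_Y)$ has degree at most $\nu$.

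Let $\Phi:\mathcal C\to\mathcal F$ be the functor of Section 8. The dimensions of the simple objects of $\mathcal F$ form the normalized Perron–Frobenius eigenvector of the integer matrix $N_{\Phi Y}$. The eigenvalue $d_Y$ is simple, so all dimensions in $\mathcal F$, and hence in $\mathcal Z(\mathcal F)$, lie in $K$.

**Conjugate objects.** *Let $\sigma$ be an automorphism of $\overline{\mathbb Q}$ fixing $K$, and let $W\in\mathcal F$ be simple. Then there is a simple $W'\in\mathcal F$ with $d_{W'}=d_W$ and*
$$s(A,W')=\sigma\big(s(A,W)\big)\quad\text{for all }A\in\mathcal F .$$

**Proof.** In the modular category $\mathcal Z(\mathcal F)$, the $\chi_W$ are all the characters of the fusion ring, and
$$\sum_V\chi_W(V)\,\chi_W(\bar V)=\dim\mathcal Z(\mathcal F)/d_W^2$$
(see [8]). Hence $\sigma\circ\chi_W=\chi_{W'}$ for some simple $W'\in\mathcal Z(\mathcal F)$. Applying $\sigma$ to the displayed formula gives $d_{W'}=d_W$. For $V\in\mathcal F^{\rm rev}$ we have $\chi_{W'}(V)=\sigma(d_V)=d_V$. So $W'$ centralizes $\mathcal F^{\rm rev}$ and lies in $\mathcal F$. The formula for $s(A,W')$ follows because $d_A\in K$. $\square$

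**Roots of unity.** *Every root of unity $\zeta\ne1$ has a conjugate $\zeta'$ over $K$ with $|1-\zeta'|\ge2^{1-\nu}$.*

**Proof.** Suppose $\zeta$ has $f$ conjugates over $\mathbb Q$ and $h$ conjugates over $K$, so that $\nu h\ge f$. If the assertion failed, the norm of the non-zero algebraic integer $1-\zeta$ would have absolute value less than $2^{(1-\nu)h}\,2^{f-h}\le1$. This is impossible. $\square$

Fix $A\in\mathcal A$ and choose $j$ with $M_{A,Y_j}\ne1$. Since $\deg A=0$, the change of braiding in Section 8 does not affect monodromies with $A$. Decomposing $\Phi(A\otimes Y_j)$ into isotypic components and using (1), we get
$$s(A,Y_j)=\sum_Bw_B\,\zeta_B,\qquad \sum_Bw_B=1 .$$
The weights $w_B$ lie in $K$ and are at least $D^{-2}$ by (2). The $\zeta_B$ are ratios of twists in $\mathcal F$, hence roots of unity [1, 25], and one of them differs from 1.

Choose $\sigma$ fixing $K$ that moves this root to a distance at least $2^{1-\nu}$ from 1. Let $W'$ be the corresponding conjugate of $\Phi Y_j$, and write $W'=\Phi W_A$ with $W_A\in\mathcal C$ simple. Then $d_{W_A}\le D$ and
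$$1-{\rm Re}\,s(A,W_A)=\tfrac12\sum_Bw_B\,|1-\sigma\zeta_B|^2\ \ge\ 2^{1-2\nu}D^{-2}.$$
So (7) holds with $\gamma=2^{1-2\nu}D^{-2}$.

The set $\mathcal A$ has at most $D^2$ elements, so the object $Z$ of Section 6 has dimension at most $1+D^4$. The bounds (8) therefore depend only on $D$ and $\nu$. This gives the constant $\Lambda$.

A bound on the global dimension bounds the rank and the fusion coefficients. By Ocneanu rigidity [9], each fusion ring has only finitely many braided categorifications. So only finitely many $\mathcal C_0$ occur. If $P$ is trivial, then
$$\dim\mathcal C=|U|\cdot\dim\mathcal C_0\le\Lambda^2,$$
and the same argument applies to $\mathcal C$ itself. This completes the proof of the Finiteness Theorem.
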